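# Learning Automata under Persistent Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that deterministic finite automata are exactly learnable in polynomial time from equivalence queries and membership queries whose answers are persistently wrong with any probability below one half. We then remove the equivalence queries, obtaining a learner for arbitrary distributions whose only source of labels is the noisy oracle. Both results extend to unambiguous automata and decision trees.

## 1 Introduction

Active learning builds a model of a system by asking questions about it. Angluin's algorithm L\* [1] finds the minimal deterministic finite automaton (DFA) of a regular language in polynomial time, using membership and equivalence queries. Its analysis needs every answer to be correct. If the answers come from a human expert, an approximate implementation or a language model, some will be wrong, and asking again may reproduce the same mistake.

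The standard model of this situation is *persistent noise* [9]. The label of each word is flipped independently with probability $\eta<1/2$, once and for all. Ron and Rubinfeld [15] showed in 1993 that a DFA can be approximated under the uniform distribution in this model. To our knowledge, two questions have remained open since: whether a DFA can be identified *exactly* in polynomial time with the help of equivalence queries, and whether it can be approximated under *arbitrary* distributions.

In this paper we answer both. Our exact learner returns the minimal DFA in time polynomial in the number of states, the alphabet size, the counterexample length and $1/(1-2\eta)$. It is not told $\eta$, and the teacher may choose counterexamples with full knowledge of the noise. The error probability may also depend on the state that a word reaches.

The starting point is that a correct observation table has low rank, while the noise has small operator norm on all tables simultaneously. One table can therefore predict the label of a word $xy$, provided that it contains enough rows resembling $x$ and enough columns resembling $y$. The difficulty is that some words resemble few others, and the learner cannot tell which. We run a separate copy of L\* after each prefix and feed it the predictions. A copy that runs too long has been misled many times. We show that a batch of such copies yields new rows or new columns, and that a determinant bounds how often this can happen.

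Finally, we use the same predictions to simulate the teacher from unlabelled examples. This gives a learner for every distribution, up to the weight of the few words that are individually frequent. Some exception of this kind is unavoidable.

Section 2 defines the noise model. Section 3 presents the exact learner and its analysis, and Section 4 removes the equivalence queries. Section 5 discusses limitations. Two proofs that use standard techniques are in Appendix A.

**Related Work.** Angluin and Slonim [3] introduced oracles that omit answers at random, and Bshouty and Owshanko [5] solved their problem of learning DFAs from such an oracle. Our model includes omissions. Wrong answers are harder than omissions in general, assuming that noisy parity is hard [8]. Angluin, Kriķis, Sloan and Turán [2] allow adversarial errors, at a cost polynomial in the total size of the corrupted queries. We use their idea of overriding the oracle with counterexamples. Their bound alone does not suffice here, since a constant fraction of the answers is wrong.

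Correcting a label by averaging over equivalent prefixes goes back to Ron and Rubinfeld [15]. Jackson, Shamir and Shwartzman [13] learn DNF formulas under persistent noise, also for the uniform distribution. Ye et al. [17] study L\* under noise, mainly by experiment. Closest to our setting is the CAPAL algorithm of Chen, Trivedi and Velasquez [6], which has a persistently noisy oracle and correct counterexamples, and compares two prefixes by a statistical test on suffixes. We know of no worst-case polynomial bound for it. Example 4 shows the obstacle that such tests face.

Our prediction formula is a regularised pseudoskeleton approximation [10], of the kind used in spectral learning [12]. The determinant argument is familiar from linear bandits [7]. Learning by Hankel rank without noise is developed in [4].

## 2 Fallible Oracles

Fix an alphabet $\Sigma$ with $k$ letters. We identify a language with a function $f\colon\Sigma^*\to\{-1,1\}$. For $\varphi\colon\Sigma^*\to\mathbb R$ and finite sets $X,Y$ of words, $\varphi[X,Y]$ is the matrix with entries $\varphi(xy)$. The *Hankel rank* of $\varphi$ is the supremum of the ranks of these matrices. We put $\operatorname{size}(X)=\sum_{x\in X}(|x|+1)$. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm.

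A *weighted automaton* has an initial state, a rational transition matrix for each letter and a rational output vector. It assigns a value to each word by matrix multiplication, and *accepts* the words of positive value. The language of an $n$-state DFA has Hankel rank at most $n$. That of an $n$-state unambiguous automaton has Hankel rank at most $n+1$, because counting accepting runs gives its indicator function.

**Definition 1 (Fallible oracle).** A *fallible oracle* for $f$ with *margin* $\gamma>0$ is a random function $g\colon\Sigma^*\to\{-1,0,1\}$ with independent values, whose mean $F(w)=\mathbb E\,g(w)$ satisfies $F(w)f(w)\ge\gamma$ for all $w$. Its *noise* is $\xi=g-F$.

The function $g$ is drawn once, and a membership query on $w$ returns $g(w)$. The value $0$ is an omitted answer. Equivalence queries are answered correctly, by a teacher who may know all of $g$ and the learner's past coin tosses.

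**Definition 2 (Dimension).** The oracle has *dimension at most $n$* if there are maps $\alpha,\beta\colon\Sigma^*\to\{-1,0,1\}^n$ and a real matrix $C$ with $F(xy)=\alpha(x)^\top C\,\beta(y)$ for all $x,y$.

**Example 3 (Noise models).** Let $\varphi$ take values in $\{-1,0,1\}$ and have Hankel rank $r$. If $\varphi[X_0,Y_0]$ is an invertible $r\times r$ matrix, then
$$\varphi(xy)=\varphi[\{x\},Y_0]\;\varphi[X_0,Y_0]^{-1}\;\varphi[X_0,\{y\}].$$
Hence, if $F$ is a real linear combination of such functions, its dimension is at most the sum of their ranks.

Flipping each label with probability $\eta$ gives $F=(1-2\eta)f$. The margin is then $1-2\eta$, and the dimension is at most the Hankel rank of $f$. Omissions are similar. If the error probability depends on the state reached in an $n$-state DFA for $f$, then $F$ is a combination of $n$ indicator functions of rank at most $n$, and the dimension is at most $n^2$.

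**Example 4 (Rows cannot be compared directly).** Fix $z\in\{0,1\}^t$ and consider the words $xz$ such that $x\in\{0,1\}^t$ has an odd number of ones. This language has a DFA with $O(t)$ states. Two prefixes of length $t$ with different parity are separated by $z$ and by no other suffix. The row of such a prefix thus holds a single noisy bit about its state, however many columns we ask for. Approximation under the uniform distribution avoids the issue, since the empty language is already a good approximation.

We use only one property of the noise.

**Definition 5 (Tame oracle).** The oracle is *$\Lambda$-tame* if, for all $h\ge1$ and all finite $X\subseteq\Sigma^{<h}$ and $Y\subseteq\Sigma^*$,
$$\|\xi[X,Y]\|^2\le 8\Lambda h\,\bigl(\operatorname{size}(X)+\operatorname{size}(Y)\bigr).$$

**Lemma 6.** *Let $0<\delta<1$ and $\Lambda=\ln(144(k+1)/\delta)$. A fallible oracle is $\Lambda$-tame with probability at least $1-\delta/2$.*

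The proof is in Appendix A. Since the bound holds for all $X$ and $Y$ at once, it does not matter how the learner and the teacher choose them.

## 3 Learning from a Fallible Oracle

Throughout this section we fix a target $f$ and a $\Lambda$-tame oracle of margin $\gamma$ and dimension at most $n$, with maps $\alpha,\beta$ as in Definition 2. Counterexamples have length at most $m$. We treat two variants together. In the first, $f$ has a DFA with at most $n$ states, and hypotheses are DFAs. In the second, $f$ has Hankel rank at most $n$, and hypotheses are weighted automata.

The algorithm has one parameter $s$, a power of two. It sets
$$J=s^{11},\qquad K=s^c,\qquad \tau^2=s^7K,$$
where $c\ge13$ is an absolute constant fixed in Section 3.2. We call $s$ *admissible* if
$$s\ge\max\{s_0,\ k,\ n+2,\ m+1,\ 1/\gamma,\ 8\Lambda\},$$
where $s_0\ge64$ is a sufficiently large absolute constant. The lemmas of this section that involve the oracle assume that $s$ is admissible.

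### 3.1 Observation Table

**Definition 7 (Observation table).** An *observation table* is a pair $\langle X,Y\rangle$ of sets of words with $X\subseteq\Sigma^{<s}$, $|X|\le s^3K$ and $\operatorname{size}(Y)\le s^3K$.

By tameness, every observation table satisfies $\|\xi[X,Y]\|^2\le s^2\cdot2s^4K$, and therefore
$$\|\xi[X,Y]\|\le\tau/2.\tag{1}$$

To predict the label of $xy$, we query the row of $x$ and the column of $y$, and combine them through an approximate inverse of the table. This inverse suppresses the singular values that noise could have produced.

**Definition 8 (Prediction).** Let $G=g[X,Y]$, $A=G^\top G$ and $j=|Y|$, and put
$$W=(A^j+\tau^{2j}I)^{-1}A^{j-1}G^\top .$$
The *prediction* $\pi(x,y)$ of $\langle X,Y\rangle$ is $1$ if
$$p(x,y)=g[\{x\},Y]\;W\;g[X,\{y\}]$$
is positive, and $-1$ otherwise. If $X$ or $Y$ is empty, $\pi$ is constantly $-1$.

The matrix $W$ is rational and can be computed exactly in polynomial time.

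**Lemma 9.** *Let $\langle X,Y\rangle$ be an observation table with $X,Y\neq\emptyset$, and let $M=F[X,Y]$. Then*
$$\|W\|_F^2\le\frac{n+1}{\tau^2},\qquad \|MW\|,\ \|WM\|\le\frac32,\qquad \|MWM-M\|\le3\tau .$$

*Proof.* The matrix $W$ is obtained from the singular value decomposition of $G^\top$ by replacing each singular value $\sigma$ with
$$\psi(\sigma)=\frac{\sigma^{2j-1}}{\sigma^{2j}+\tau^{2j}}.$$
Considering $\sigma\le\tau$ and $\sigma>\tau$ separately gives $\psi(\sigma)\le1/\tau$, $\sigma\psi(\sigma)\le1$ and $0\le\sigma-\sigma^2\psi(\sigma)\le\tau$. Thus
$$\|W\|\le1/\tau,\qquad \|GW\|,\ \|WG\|\le1,\qquad \|GWG-G\|\le\tau.$$

Write $G=M+\Xi$. The rank of $M$ is at most $n$, and $\|\Xi\|\le\tau/2$ by (1). So at most $n$ singular values of $G$ exceed $\tau/2$. Each of the others, of which there are at most $j$, has $\psi(\sigma)\le2^{1-2j}/\tau$. This gives the first bound. The second follows from $M=G-\Xi$. The third follows from
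$$MWM-M=(GWG-G)-\Xi WG-GW\Xi+\Xi W\Xi+\Xi .\qquad\square$$

A prediction is reliable when the row and the column can be expressed in the table with their weight spread over many entries.

**Definition 10 (Covered word).** A prefix $x$ is *$\kappa$-covered* by $X$ if $\alpha(x)=\sum_{x'\in X}u_{x'}\alpha(x')$ for some $u\in\mathbb R^X$ with $\|u\|^2\le1/\kappa$. A suffix $y$ is *$\kappa$-covered* by $Y$ if the same holds with $\beta$ and $Y$.

For instance, $x$ is $\kappa$-covered if $X$ contains $\kappa$ words with the same vector $\alpha(x)$. In Example 4 the suffix $z$ is unique of its kind, but a word that is cut inside its first half has many equivalent prefixes and many equivalent suffixes. The empty set covers nothing, since $F$ is nowhere zero. Covering is used only in the analysis.

**Lemma 11 (Covering).** *The following hold for prefixes, and likewise for suffixes.*

1. *At most $n\kappa$ words of a finite set $X$ are not $\kappa$-covered by $X$.*
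2. *Let $X_0\subseteq X_1\subseteq\cdots$ be sets of at most $N$ words. Call step $i$ productive if $X_i\setminus X_{i-1}$ contains at least $\kappa/4$ words that are not $\kappa$-covered by $X_{i-1}$. There are at most $n+n(n+1)\log_{5/4}(nN)$ productive steps.*

*Proof.* Let $\Gamma_X=\sum_{x\in X}\alpha(x)\alpha(x)^\top$, with pseudoinverse $\Gamma_X^+$. If $\alpha(x)$ lies in the range of $\Gamma_X$, the least value of $\|u\|^2$ in Definition 10 is $\alpha(x)^\top\Gamma_X^+\alpha(x)$. Summing over $x\in X$ gives the rank of $\Gamma_X$, which proves (1).

For (2), let $d(X)$ be the product of the nonzero eigenvalues of $\Gamma_X$. Up to sign, it is a coefficient of the characteristic polynomial of an integer matrix, so $d(X)\ge1$. Each eigenvalue is at most the trace, so $d(X)\le(nN)^n$.

At most $n$ steps increase the rank. In any other step the range is unchanged. On this range, with $\Delta=\Gamma_{X_i}-\Gamma_{X_{i-1}}$, we have
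$$\frac{d(X_i)}{d(X_{i-1})}=\det\bigl(I+\Gamma_{X_{i-1}}^{-1/2}\,\Delta\,\Gamma_{X_{i-1}}^{-1/2}\bigr)\ge1+\sum_{x\in X_i\setminus X_{i-1}}\alpha(x)^\top\Gamma_{X_{i-1}}^{+}\alpha(x).$$
This ratio is at least $1$, and at least $5/4$ in a productive step. Each of the at most $n+1$ stretches of constant rank therefore has at most $n\log_{5/4}(nN)$ productive steps. $\square$

The next lemma is the core of the paper. Its bound $J$ on the number of errors per prefix does not depend on $K$. This will let us choose $K$ larger than the running time of a learner that tolerates $sJ$ errors.

**Lemma 12 (Self-correction).** *For every observation table $\langle X,Y\rangle$ there is a set of fewer than $K/4$ words, called spoiled, with the following property. Let $x\in\Sigma^{<s}$ be unspoiled and $K$-covered by $X$, and let $\operatorname{size}(Q)\le K$. Then at most $J$ words $y\in Q$ are $J$-covered by $Y$ and satisfy $\pi(x,y)\ne f(xy)$.*

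*Proof.* The claim is vacuous if $X$ or $Y$ is empty. Otherwise let $M=F[X,Y]$, and consider the row vector $e_x=\xi[\{x\},Y]$ and the column vector $e'_y=\xi[X,\{y\}]$. Call $x\in\Sigma^{<s}$ *spoiled* if
$$\|e_xWM\|^2>8s^8\qquad\text{or}\qquad\|e_xW\|^2>2s/K .$$

Let $B$ be any set of $K/8$ words in $\Sigma^{<s}$. Then $\langle B,Y\rangle$ is an observation table. By (1), Lemma 9 and $\operatorname{rank}M\le n$,
$$\sum_{x\in B}\|e_xWM\|^2=\|\xi[B,Y]\,WM\|_F^2\le n\cdot\frac{\tau^2}4\cdot\frac94\le s^8K,$$
$$\sum_{x\in B}\|e_xW\|^2=\|\xi[B,Y]\,W\|_F^2\le\frac{\tau^2}4\cdot\frac{n+1}{\tau^2}\le\frac s4 .$$
So neither condition holds for all words of $B$. Each condition thus holds for fewer than $K/8$ words, and fewer than $K/4$ words are spoiled.

Now let $x$ be unspoiled and $K$-covered with coefficients $u$, and let $y$ be $J$-covered with coefficients $v$. Then
$$F[\{x\},Y]=u^\top M,\qquad F[X,\{y\}]=Mv,\qquad F(xy)=u^\top Mv .$$
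Put $z=g[\{x\},Y]\,W=(u^\top M+e_x)W$. This row vector does not depend on $y$. We have
$$p(x,y)-F(xy)=u^\top(MWM-M)v+e_xWMv+ze'_y .$$
The first term has absolute value at most $3\tau/\sqrt{KJ}=3s^{-2}$. The second has absolute value at most $\sqrt{8s^8/J}=\sqrt8\,s^{-3/2}$. Since $s\ge64$, these bounds sum to less than $1/(2s)$. As $F(xy)f(xy)\ge1/s$, a wrong prediction requires $|ze'_y|>1/(2s)$.

It remains to count such $y$. We have
$$\|z\|\le\tfrac32K^{-1/2}+(2s/K)^{1/2}\le2(s/K)^{1/2}.$$
Applying (1) to the table $\langle X,Q\rangle$ gives
$$\sum_{y\in Q}(ze'_y)^2=\|z\,\xi[X,Q]\|^2\le\frac{4s}K\cdot\frac{\tau^2}4=s^8 .$$
Hence at most $4s^{10}\le J$ words $y\in Q$ have $|ze'_y|>1/(2s)$. $\square$

### 3.2 The Learning Algorithm

We first need a version of L\* that tolerates a bounded number of errors. In counting its steps, an oracle call on $y$ costs $|y|+1$ steps, and reading a counterexample costs at least one.

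**Lemma 13 (Local learner).** *There are a polynomial $P$ and a deterministic learner with the following property. Suppose that $k\le s$, that the target has a DFA with at most $s$ states, and that the counterexamples are correct and shorter than $s$. Let the learner query an arbitrary function $q\colon\Sigma^*\to\{-1,1\}$ in place of the target.*

*The learner first conjectures the empty language, without making any step, and afterwards conjectures DFAs. As long as at most $E$ of the distinct words it has asked were answered wrongly, it has made at most $P(s,E)$ steps in total.*

*The same holds for targets of Hankel rank at most $s$, with weighted automata as conjectures.*

The proof is in Appendix A. We fix $c\ge13$ such that $K=s^c>P(s,sJ)$ for all $s\ge2$.

The main algorithm maintains a finite prefix-closed set $T$ of words. A *leaf* of $T$ is a word outside $T$ all of whose proper prefixes are in $T$. Every word outside $T$ is uniquely of the form $xy$ with $x$ a leaf.

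Each word of $T$ has a stored label. Each leaf $x$ has its own local learner, whose target is $y\mapsto f(xy)$ and whose oracle is $y\mapsto\pi(x,y)$. These targets have at most $n$ states in the first variant, and Hankel rank at most $n$ in the second.

The *hypothesis for $T$* is the prefix tree of $T$, with its stored labels and with the current conjecture of each local learner attached at its leaf. It is a DFA in the first variant and a weighted automaton in the second.

**Algorithm 1.** The procedure Learn($s$).

```
 1  X ← ∅, Y ← ∅; every stored label is initially −1
 2  repeat s³ times                                        (one phase)
 3      let π be the prediction of ⟨X, Y⟩;  B ← ∅
 4      start a new local learner at every leaf of X
 5      while |B| < K
 6          submit the hypothesis for X ∪ B
 7          if the teacher accepts it, return it
 8          let w be the counterexample; if |w| ≥ s, abort
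 9          if w ∈ X ∪ B, negate the stored label of w
10          else write w = xy, where x is a leaf of X ∪ B
11              pass y to the learner at x, and run it until its next
                conjecture or until it has made K steps in total
12              if it has made K steps
13                  let Q_x be the set of words it has asked
14                  B ← B ∪ {x}
15                  start a new local learner at xa for every a ∈ Σ
16      choose x ∈ B uniformly at random
17      X ← X ∪ B,  Y ← Y ∪ Q_x
18  abort
```

The full algorithm calls Learn($s$) for the powers of two $s\ge\max\{s_0,k\}$, in increasing order, until a call returns. In the first variant it then minimises the result.

Line 17 treats rows and columns differently. It adds all exhausted prefixes as rows, but adds the queries of only one of them as columns. Adding the queries of all of them would violate the size bound on $Y$, on which (1) depends.

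### 3.3 Termination and Query Complexity

**Lemma 14 (Invariant).** *At the start and end of every phase, $\langle X,Y\rangle$ is an observation table. Every $x\in B$ satisfies $x\in\Sigma^{<s}\setminus X$ and $\operatorname{size}(Q_x)\le K$, and $\pi(x,y)\ne f(xy)$ for more than $sJ$ words $y\in Q_x$.*

*Proof.* A local learner makes no step until it receives a counterexample. So each word added to $B$ is a leaf that is a prefix of a counterexample shorter than $s$. Its learner has made $K$ steps, whence $\operatorname{size}(Q_x)\le K$. Each phase thus increases $|X|$ by $K$ and $\operatorname{size}(Y)$ by at most $K$, and there are at most $s^3$ phases.

The word $y$ on line 11 is a correct counterexample to the conjecture at $x$. As $K>P(s,sJ)$, Lemma 13 shows that the learner at $x$ received more than $sJ$ wrong answers. $\square$

Call a completed phase *productive* if at least one of the following holds, with $X$ and $Y$ taken at the start of the phase:

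- $B$ contains at least $K/4$ words that are not $K$-covered by $X$;
- for the $x$ chosen on line 16, $Q_x\setminus Y$ contains at least $J$ words that are not $J$-covered by $Y$.

**Lemma 15 (Progress).** *Whenever line 16 is reached, the phase is productive with probability at least $1/2$, conditionally on everything that happened before.*

*Proof.* Suppose that the first condition fails. By Lemma 12, more than half of the words $x\in B$ are both $K$-covered and unspoiled. Fix such an $x$.

By Lemma 14, more than $sJ$ words of $Q_x$ were predicted wrongly. By Lemma 12, at most $J$ of them are $J$-covered by $Y$. By Lemma 11(1), at most $nJ$ of the others belong to $Y$. At least $(s-1-n)J\ge J$ words remain, so choosing $x$ satisfies the second condition. $\square$

**Query complexity.** The following bounds hold for every $s\ge k$, admissible or not. A phase starts at most $1+s^4K$ local learners, and each receives at most $K$ counterexamples. A stored label is negated at most once, since it is correct afterwards. Each local oracle call takes $|X|+|Y|$ membership queries and polynomial time. Hence Learn($s$) runs in time polynomial in $s$, apart from reading one long counterexample on line 8.

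**Theorem 16 (Exact learning).** *Let $f$ be accepted by a DFA with at most $n$ states. Let $g$ be a fallible oracle for $f$ with margin $\gamma$ and dimension at most $n$, and let the counterexamples have length at most $m$. For every $0<\delta<1$, with probability at least $1-\delta$ the algorithm returns the minimal DFA of $f$ in time polynomial in $n$, $k$, $m$, $1/\gamma$ and $\log(1/\delta)$. All its hypotheses are DFAs, and it is given none of $n,m,\gamma,\delta$.*

*With weighted automata as hypotheses, it learns every $f$ of Hankel rank at most $n$ within the same bounds.*

*Proof.* Anything the algorithm returns has been accepted by the teacher. By Lemma 6, with probability at least $1-\delta/2$ the oracle is $\Lambda$-tame for $\Lambda=\ln(144(k+1)/\delta)$. Fix such an oracle and the least admissible $s$. The calls up to and including Learn($s$) take polynomial time. It suffices to show that Learn($s$) aborts with probability at most $\delta/2$.

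As $s>m$, it can abort only by completing all $s^3$ phases. Apply Lemma 11(2) to the successive sets $X$ with $\kappa=K$, and to the successive sets $Y$ with $\kappa=J$, in both cases with $N=s^3K$. This bounds the number of productive phases by $O(s^2\log s)$, which is at most $s^3/4$ by the choice of $s_0$.

For $i\le s^3$, let $Z_i=1$ if phase $i$ is productive or is never completed, and $Z_i=0$ otherwise. By Lemma 15, $Z_i=1$ has probability at least $1/2$ given the earlier variables. An abort implies $\sum_iZ_i\le s^3/4$. By the Azuma–Hoeffding inequality, this has probability at most $e^{-s^3/8}\le e^{-\Lambda}\le\delta/2$. $\square$

**Corollary 17.** *Under persistent noise of any rate $\eta<1/2$, DFAs, unambiguous automata and decision trees are exactly learnable from membership and equivalence queries. The time is polynomial in the target size, the alphabet size, the counterexample length and $1/(1-2\eta)$. For the last two classes, the hypotheses are weighted automata.*

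*Proof.* For automata, combine Theorem 16 with Example 3.

A decision tree with $t$ leaves on $d$ variables accepts a disjoint union of at most $t$ subcubes. As a language $f\subseteq\{0,1\}^d$, it has an unambiguous automaton with at most $t(d+1)$ states. The learner itself answers $-1$ to queries of length other than $d$, and restricts its hypotheses to length $d$.

The resulting oracle has mean $(1-2\eta)f-2\eta\chi$, where $\chi$ is the indicator function of the words of length other than $d$. Its margin is $1-2\eta$, and its dimension is $O(td)$ by Example 3. $\square$

## 4 Learning without Counterexamples

We now drop the teacher. The learner receives unlabelled words from an unknown distribution $D$ on $\Sigma^{\le m}$, and the fallible oracle is its only source of labels.

**Example 18 (Frequent words).** Let $D$ be concentrated on one word $z$. The oracles for $\emptyset$ and $\{z\}$ differ only in the distribution of $g(z)$. Under noise of rate $\eta$, every learner therefore misclassifies $z$ with probability at least $\eta$ for one of these two targets.

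Frequent words turn out to be the only obstacle. We first show that a table built from random examples labels almost all other words correctly.

**Lemma 19 (Labelling).** *Let the oracle be $\Lambda$-tame and $s$ admissible. In time polynomial in $s$, one can compute a set $Z$ of words and a labelling $\ell$ such that, in expectation over the examples drawn,*
$$D\{w\notin Z:\ell(w)\ne f(w)\}\le12/s .$$
*The labelling can be evaluated in time polynomial in $s$ using the oracle.*

*Proof.* Let $N=s^2K$. We draw three samples.

- Draw $s^2N$ words, and let $T$ be the set of their prefixes, so that $|T|\le s^3N$. Write each $w\notin T$ as $x_wy_w$, with $x_w$ a leaf of $T$.
- Draw $N$ words. For those outside $T$, put $x_w$ into $X$ and $y_w$ into $Y$. Then $\langle X,Y\rangle$ is an observation table. Define $\ell(w)=\pi(x_w,y_w)$ outside $T$, and $\ell(w)=-1$ on $T$.
- Draw $3s^5N^2$ words, and let $Z$ be the set of these words.

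Let $V$ consist of $T$ together with the words $xy\in\Sigma^{\le m}$ such that $x$ is a leaf of $T$ and one of the following holds:

- $y\in Y$;
- $x$ is unspoiled and $K$-covered, $y$ is $J$-covered, and $\pi(x,y)\ne f(xy)$.

Any $J+1$ words shorter than $s$ have total size at most $K$. By Lemma 12, the second case therefore contributes at most $J$ words per leaf. Hence
$$|V|\le|T|+k|T|(N+J)\le3s^4N^2.$$

Let $w$ be a fresh example. If $w\notin Z$ and $\ell(w)\ne f(w)$, one of four events occurs.

*(a) $w\in V\setminus Z$.* A word of probability $\rho$ is missed by $t$ draws with probability $(1-\rho)^t$, and $\rho(1-\rho)^t\le1/t$. As the third sample is independent of $V$, this event has probability at most $1/s$.

*(b) $w\notin T$, and $x_w$ is spoiled or belongs to $X$.* Call $x$ *common* if it is a prefix of a random example with probability above $1/(sN)$. There are at most $s^2N$ common words, and each is missing from $T$ with probability at most $e^{-s}$. By the choice of $s_0$, some leaf is common with probability at most $1/s$. If no leaf is common, the event has probability at most $(N+K/4)/(sN)\le2/s$. The total is at most $3/s$.

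*(c) $w\notin T$, $x_w\notin X$, and $x_w$ is not $K$-covered by $X$.* Then $x_w$ is not $4K$-covered by $X'=X\cup\{x_w\}$. Indeed, in such a covering the coefficient $u_0$ of $x_w$ would satisfy $|u_0|\le1/2$, and dividing the other coefficients by $1-u_0$ would give a $K$-covering by $X$.

Given $T$, the $N+1$ draws consisting of the second sample and $w$ are exchangeable, and $X'$ is a symmetric function of them. By Lemma 11(1), at most $4nK$ of these draws produce a prefix that no other draw produces and that is not $4K$-covered by $X'$. The event thus has probability at most $4nK/(N+1)\le4/s$.

*(d) $w\notin T$, $y_w\notin Y$, and $y_w$ is not $J$-covered by $Y$.* The same argument gives probability at most $4/s$.

The four bounds sum to $12/s$. $\square$

**Theorem 20 (Arbitrary distributions).** *Let $f$ and $g$ be as in Theorem 16, and let $D$ be any distribution on $\Sigma^{\le m}$. There is a learner that is given $n,m,\gamma,\varepsilon,\delta$, unlabelled examples from $D$, and access to $g$, and that runs in time at most a polynomial $R$ in $n,k,m,1/\gamma,1/\varepsilon,1/\delta$. With probability at least $1-\delta$ it returns a DFA $H$ such that*
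$$D\{w:H(w)\ne f(w)\}\ \le\ \varepsilon+D\{w:D(w)>1/R\}.$$
*For targets of Hankel rank at most $n$, the same holds with a weighted automaton $H$.*

*Proof.* We bound the failure probability by $3\delta$; replacing $\delta$ with $\delta/3$ gives the statement.

Let $t$ be the time bound of Theorem 16, and let $b=\lceil(2/\varepsilon)\ln(t/\delta)\rceil$. Apply Lemma 19 with the least admissible $s\ge12tb/\delta$. Then run the exact learner for at most $t$ steps. To answer an equivalence query, draw $b$ fresh examples. Return one outside $Z$ on which the hypothesis differs from $\ell$, and accept the hypothesis if there is none.

Compare this run with an ideal run that uses $f$ in place of $\ell$. The ideal run receives only correct counterexamples. By the proof of Theorem 16, except with probability $\delta$, the oracle is tame and the ideal run stops within $t$ steps. For a tame oracle, the two runs differ only if $\ell$ is wrong on one of the at most $tb$ examples outside $Z$. This has probability at most $12tb/s\le\delta$.

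In the ideal run, a hypothesis whose errors outside $Z$ have weight above $\varepsilon/2$ is accepted with probability at most $t(1-\varepsilon/2)^b\le\delta$. Finally,
$$D(Z)\le\varepsilon/2+D\{w:D(w)>\varepsilon/(2|Z|)\}.$$
Since $|Z|$ is polynomially bounded, we can take $R$ to exceed both the running time and $2|Z|/\varepsilon$. $\square$

In particular, if no single word has probability above $1/R$, the error is at most $\varepsilon$.

## 5 Discussion

Our results establish polynomial bounds, but the degree of the polynomial is large, and we make no claim that Algorithm 1 is practical. Most of the cost comes from the bound on the local learner, which determines $K$. A local learner that keeps its table after finding an error should do better.

The proofs use the noise only through Definition 5, so they also apply to dependent errors that satisfy this bound. They do need the mean of the oracle to have small dimension. We do not know whether DFAs remain learnable when each word has its own, arbitrarily chosen, error probability below $\eta$.

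Without noise, functions of small Hankel rank can be learned over any field [4]. Our self-correction averages over the reals, and it does not cover languages whose rank is small only over a finite field.

Finally, one may ask for the same result for tree automata and other algebraic recognisers. Lemmas 9 and 11 carry over to matrices indexed by terms and contexts. The obstacle is Lemma 6: a word has at most $s$ prefixes shorter than $s$, whereas a large tree can have many small subtrees.

## A Omitted Proofs

**Proof of Lemma 6.** Fix nonempty $X$ and $Y$, and let $z=\operatorname{size}(X)+\operatorname{size}(Y)$. It suffices to treat the least $h$ with $X\subseteq\Sigma^{<h}$. For unit vectors $a\in\mathbb R^X$ and $b\in\mathbb R^Y$,
$$a^\top\xi[X,Y]\,b=\sum_wc_w\,\xi(w),\qquad c_w=\sum_{xy=w}a_xb_y .$$
Each $c_w$ has at most $h$ terms, so $\sum_wc_w^2\le h$ by the Cauchy–Schwarz inequality. The variables $\xi(w)$ are independent, have mean zero and lie in intervals of length $2$. By Hoeffding's inequality, the sum exceeds $\theta=\sqrt{2hz\Lambda}$ in absolute value with probability at most $2e^{-z\Lambda}$.

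The unit sphere of $\mathbb R^d$ has a $1/4$-net with at most $9^d$ points. The norm of a matrix is at most twice the maximum of its bilinear form over two such nets [16, Chapter 4]. Hence $\|\xi[X,Y]\|^2>4\theta^2=8\Lambda hz$ has probability at most $2\cdot9^ze^{-z\Lambda}$.

A pair $(X,Y)$ with a given $z$ is determined by a string of length $z$ over $\Sigma$ and a separator, together with the position at which $X$ ends. There are at most $(2k+2)^z$ such pairs. The total failure probability is at most
$$\sum_{z\ge1}2\bigl(18(k+1)e^{-\Lambda}\bigr)^z=\sum_{z\ge1}2(\delta/8)^z\le\delta/2.\qquad\square$$

**Proof of Lemma 13.** We add the suffixes of counterexamples as columns, following Maler and Pnueli [14] and, for weighted automata, [11]. Counterexamples override the oracle, as in [2].

Let $\varphi$ be the target. Let $\tilde q$ agree with $\varphi$ on the counterexamples received so far, whose labels are known, and with $q$ elsewhere. Let $U$ be the set of suffixes of these counterexamples, including the empty word $\epsilon$. Put $\operatorname{row}(x)=(\tilde q(xe))_{e\in U}$.

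The learner maintains a prefix-closed set $S$ containing $\epsilon$. The rows of $S$ are pairwise distinct in the first variant, and linearly independent in the second. To *close* the table, it adds a word $xa$ with $x\in S$ and $a\in\Sigma$ to $S$ whenever this property is preserved, until there is no such word. There are then unique coefficients with
$$\operatorname{row}(xa)=\sum_{x'\in S}M_a[x,x']\operatorname{row}(x'),$$
where in the first variant each row of $M_a$ is required to be a unit coordinate vector. The conjecture has states $S$, initial state $\epsilon$, transition matrices $M_a$ and outputs $\tilde q(x)$. Since $U$ is suffix-closed, induction on $|e|$ shows that its value from state $x$ on $e\in U$ is $\tilde q(xe)$. In particular, it is correct on all previous counterexamples.

On receiving a counterexample $w$, the learner asks $q(w)$ and updates $\tilde q$ and $U$. If $w$ is the first counterexample, or if $q(w)\ne\varphi(w)$, it *restarts* by setting $S=\{\epsilon\}$. In either case it then closes the table.

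If there is no restart, $\tilde q$ is unchanged, and $S$ must grow. Otherwise, uniqueness of the coefficients on the old columns would give the same conjecture as before, yet this conjecture would now be correct on $w$.

Suppose that at most $E$ words have been answered wrongly. Then there have been at most $E+1$ restarts. Every word of $U$ is shorter than $s$, so a wrongly answered word occurs in at most $s$ rows. The remaining rows of $S$ are rows of the Hankel matrix of $\varphi$ restricted to $U$. They are distinct or independent, respectively, so there are at most $s$ of them. Therefore $|S|\le s(E+1)$.

It follows that the learner has received at most $(E+1)(s(E+1)+1)$ counterexamples, each contributing at most $s$ columns. Since $S$ is prefix-closed, its words are shorter than $|S|$. The tables, the queries and the linear systems, whose entries are $\pm1$, thus all have size polynomial in $s$ and $E$. So does the number of steps. $\square$
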